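\documentclass[11pt,letterpaper]{article}
\usepackage{mathpazo}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\poly}{\mathrm{poly}}
\renewcommand{\P}{\mathsf{P}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\ZPP}{\mathsf{ZPP}}

\title{Tight Approximation Hardness for Single-Source Directed \emph{k}-Edge-Connectivity with Almost Polynomially Many Terminals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $k$-connected directed Steiner tree problem ($k$-DST) asks for a cheapest subgraph of an $N$-vertex digraph with $k$ disjoint paths from a root to each terminal in a set $T$. Serving the terminals one at a time gives a $|T|$-approximation. Liao, Chen, Laekhanukit and Zhang proved hardness $\Omega(|T|/\log|T|)$ assuming $\NP\neq\ZPP$, and $\Omega(|T|)$ assuming the Strongish Planted Clique Hypothesis.

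We prove the following for every constant $\eps>0$.
\begin{itemize}
\item It is $\NP$-hard to approximate $k$-DST within $(1-\eps)|T|$. This holds for every number of terminals from $2$ up to $N^{1/(\log\log N)^7}$, even on acyclic graphs with costs in $\{0,1\}$.
\item The same bound holds, in the same range, for two undirected problems: single-source $k$-vertex-connectivity and $k$-edge-connected group Steiner tree.
\end{itemize}
The reductions are deterministic. The main ingredient is a new polynomial-size PCP whose verifier can be laid out along a path, and which rejects even if the prover controls all but an $\eps$ fraction of that path.
\end{abstract}

\section{Introduction}

A network that broadcasts from one source should keep its clients connected when a few links fail. The \emph{$k$-connected directed Steiner tree} problem ($k$-DST) models this task. Its input is a digraph on $N$ vertices with arc costs, a root $r$, a terminal set $T$ and an integer $k$. One has to buy a cheapest set of arcs containing $k$ arc-disjoint paths from $r$ to each terminal.

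For one terminal this is a minimum-cost flow problem. The union of optimal flows for the individual terminals is therefore a $|T|$-approximation. Liao, Chen, Laekhanukit and Zhang~\cite{LCLZ22} showed that one cannot do much better: there is a lower bound of $\Omega(|T|/\log|T|)$ unless $\NP=\ZPP$. They start from label cover instances of large constant degree, so $|T|$ is a large constant in their theorem. Under the Strongish Planted Clique Hypothesis (SPCH) of~\cite{MRS21}, they also excluded $o(|T|)$-approximations running in time $f(|T|)\poly(N)$.

We show that the trivial algorithm is optimal, including its leading constant, even when the number of terminals is almost polynomial in $N$. Call an integer function $q$ \emph{admissible} if $q(N)$ can be computed in time $\poly(N)$ and, for all large $N$,
\[
2\le q(N)\le N^{1/(\log\log N)^7}.
\]

\begin{theorem}\label{thm:dst}
For every constant $\eps>0$ and every admissible $q$, it is $\NP$-hard to approximate $k$-DST within $(1-\eps)|T|$ on instances with $N$ vertices and $|T|=q(N)$. This holds on simple acyclic digraphs with costs in $\{0,1\}$, for both arc-disjoint and internally vertex-disjoint paths.
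\end{theorem}

At the bottom of the range, Theorem~\ref{thm:dst} gives hardness $|T|-\eps$ for each fixed $|T|\ge2$. In particular, the conclusion previously drawn from SPCH follows from $\P\ne\NP$. At the top of the range, it gives $\NP$-hardness within $N^{\Omega(1/(\log\log N)^7)}$. This improves the factor $2^{\log^{1-\eps}N}$ of Cheriyan, Laekhanukit, Naves and Vetta~\cite{CLNV14}, which assumes that $\NP$ has no quasi-polynomial-time algorithms. See Table~\ref{tab}.

\begin{table}[h]
\centering
\begin{tabular}{l|l|l|l}
Source & Lower bound & Number of terminals & Assumption\\ \hline
\cite{LCLZ22} & $\Omega(|T|/\log|T|)$ & large constant & $\NP\ne\ZPP$\\
\cite{LCLZ22} & $\Omega(|T|)$ & large parameter & SPCH\\
This paper & $(1-\eps)|T|$ & $2\le|T|\le N^{1/(\log\log N)^7}$ & $\P\ne\NP$
\end{tabular}
\caption{Lower bounds for $k$-DST in terms of $|T|$. The upper bound is $|T|$.}
\label{tab}
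\end{table}

The lower bounds of~\cite{LCLZ22} extend to two undirected problems, the single-source $k$-vertex-connected Steiner tree problem ($k$-ST) and the $k$-edge-connected group Steiner tree problem ($k$-GST). Ours does too, and it again matches the trivial algorithm.

\begin{theorem}\label{thm:undirected}
For every constant $\eps>0$ and every admissible $q$, it is $\NP$-hard to approximate within $(1-\eps)q(N)$ both $k$-ST with $q(N)$ terminals and $k$-GST with $q(N)$ groups, where $N$ is the number of vertices.
\end{theorem}

We do not reach $|T|=N^{\Omega(1)}$, and we leave the tight bound in that range open. The exponent $7$ is not optimized, but our method inherently loses a factor of order $\log\log N$ there. As in the main theorem of~\cite{LCLZ22}, the requirement $k$ is large in our instances. That paper also states bounds in terms of $k$ and the number of layers, which we neither use nor address.

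\paragraph*{Related work.}
For $k=1$ there is a polynomial-time $|T|^\eps$-approximation~\cite{CCC99} and a $\log^{2-\eps}N$ lower bound~\cite{HK03}. Superpolylogarithmic conditional lower bounds have appeared recently~\cite{DSTa,DSTb}. Nontrivial algorithms are also known for $k=2$~\cite{GL17} and for graphs of small depth~\cite{Lae16}. For large $k$, hardness results follow the padding technique of Kortsarz, Krauthgamer and Lee~\cite{KKL04}, combined with label cover instances of small degree or alphabet~\cite{CLNV14,Lae14,Man19,MZ24}.

To get a gap that grows with $N$ under $\P\ne\NP$, one needs a low-error PCP of polynomial size. For label cover with a polynomial alphabet, the results of~\cite{MR10,DS14} give only inverse polylogarithmic error. Feige's system with $q$ provers~\cite{Fei98} suits $q$ terminals well, but it has size $n^{O(\log q)}$. Much smaller error is attained, with more queries, by Dinur, Fischer, Kindler, Raz and Safra~\cite{DFKRS11} and by Dinur, Harsha and Kindler~\cite{DHK15}.

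Our PCP borrows its algebra from the last two papers. This includes the recursion of depth $O(\log\log n)$ over a fixed field, the degree reduction by substituting powers of a variable, and the decoding of one polynomial at each point. The new parts are the layout of the recursion along a path and the redundancy that makes it sound on every small fraction of the path. The sampling step in Section~\ref{sec:dst} is in the spirit of~\cite{Fei98} and of the degree reduction in~\cite{MR10}. Our padding gadgets are variants of those in~\cite{KKL04,LN09,LCLZ22}.

\paragraph*{Organization.}
Section~\ref{sec:prelim} collects the tools and states the PCP theorem that we need. Section~\ref{sec:overview} explains the ideas, and Section~\ref{sec:pcp} constructs the PCP. Sections~\ref{sec:dst}, \ref{sec:gst} and~\ref{sec:st} give the reductions to $k$-DST, $k$-GST and $k$-ST.

\section{Preliminaries}\label{sec:prelim}

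Logarithms are binary. The degree of a polynomial means its total degree unless we say otherwise. The letter $n$ denotes the size of a 3-CNF formula $\varphi$.

\paragraph*{The Undirected Problems.}
Both problems are posed on an undirected graph with edge costs and a root $r$. In $k$-ST, every terminal needs $k$ internally vertex-disjoint paths from $r$. In $k$-GST, we are given vertex sets $T_1,\dots,T_q$, called groups, and every group needs $k$ edge-disjoint paths from $r$ that end in it.

\paragraph*{Two Known Theorems.}
The first is the PCP theorem~\cite{AS98,ALMSS98} after randomness-efficient sequential repetition; see~\cite[Section~1]{DHK15}.

\begin{theorem}\label{thm:pcp}
3SAT has a nonadaptive polynomial-time verifier that uses a string $\rho$ of $O(\log n)$ random bits and reads $O(\log n)$ bits from a proof of length $\poly(n)$. If $\varphi$ is satisfiable, some proof is always accepted. Otherwise, every proof is accepted with probability at most $1/n$.
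\end{theorem}

The second is the line-point test, in the form proved by Harsha, Kumar, Saptharishi and Sudan~\cite{HKSS24}.

\begin{theorem}\label{thm:ldt}
There is a constant $\tau\in(0,1]$ with the following property. Let $\F$ be a finite field, $m\ge2$, $s\ge1$ and $(s/|\F|)^\tau<\eta<1/2$. Let $A:\F^m\to\F$, and assign to every line in $\F^m$ a polynomial of degree at most $s$ on that line. Suppose that, for a random line and a random point on it, the assigned polynomial agrees with $A$ with probability at least $2\eta$. Then some $m$-variate polynomial of degree at most $s$ agrees with $A$ on at least an $\eta$ fraction of $\F^m$.
\end{theorem}

We use it in the following standard list form.

\begin{lemma}\label{lem:list}
Let $\F$ be sufficiently large, $m\ge 2$, $1\le s\le|\F|^{1/4}$ and $\eta=|\F|^{-\tau/4}$. For $A:\F^m\to\F$, let $S_s(A)$ be the set of polynomials of degree at most $s$ that agree with $A$ on at least an $\eta/2$ fraction of $\F^m$. Call a point $y$ \emph{explained} if $f(y)=A(y)$ for some $f\in S_s(A)$.

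Then $|S_s(A)|\le4/\eta$. Moreover, for every family $(R_{x,x'})_{x,x'\in\F^m}$ of univariate polynomials of degree at most $s$,
\[
\Pr_{x,x'\in\F^m,\ v\in\F}\big[R_{x,x'}(v)=A(x+vx')\text{ and }x+vx'\text{ is not explained}\big]\le3\eta .
\]
\end{lemma}

\begin{proof}
Distinct members of $S_s(A)$ agree on at most an $|\F|^{-3/4}$ fraction of the points. If there were $\ell=\lceil4/\eta\rceil$ members, inclusion-exclusion would give $1\ge\ell\eta/2-\ell^2|\F|^{-3/4}$. This is false for large $\F$.

Suppose the probability exceeds $3\eta$. Let $A'(y)=y_1^{s+1}$ at explained points, and $A'(y)=A(y)$ elsewhere. Discard the case $x'=0$, and keep the best polynomial for each line. Then $A'$ passes the line-point test with probability at least $3\eta-1/|\F|\ge2\eta$. By Theorem~\ref{thm:ldt}, some $f$ of degree at most $s$ agrees with $A'$ on an $\eta$ fraction of the points. It agrees with $y_1^{s+1}$ on at most an $(s+1)/|\F|\le\eta/2$ fraction. So the unexplained points at which $f$ agrees with $A$ form at least an $\eta/2$ fraction of $\F^m$. But then $f\in S_s(A)$, and these points are explained.
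\end{proof}

\paragraph*{Path Tests.}
A \emph{path test} has a set $\Omega$ of random strings, a sequence of $M$ \emph{stages}, and the following data.
\begin{itemize}
\item There are finitely many \emph{registers}. Each has a finite range and is \emph{alive} on an interval of stages. An \emph{assignment} gives a value to every register. Its \emph{label} at stage $i$ is its restriction to the registers alive at $i$. We write $\Sigma_i$ for the set of possible labels.
\item Each stage $i$ has a \emph{question} $Q_i(\omega)$ for every $\omega\in\Omega$. We require that $|\Omega|$ and the sizes of the nonempty fibers $Q_i^{-1}(Q)$ be powers of two.
\item For each $\omega$ and $i$, some labels in $\Sigma_i$ are \emph{legal}. An assignment is \emph{accepted on $\omega$} if its label at every stage is legal.
\end{itemize}
A \emph{table} for stage $i$ maps the questions of that stage to $\Sigma_i$.

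The test is \emph{satisfiable} if there are tables $\Pi_i$ such that, for every $\omega$, some assignment accepted on $\omega$ has label $\Pi_i(Q_i(\omega))$ at every stage $i$.

The test is \emph{$(\Lambda,\eps)$-sound} if the following holds for every choice of lists $L_i(Q)\subseteq\Sigma_i$ of size at most $\Lambda$. For at least a $1-\eps$ fraction of the strings $\omega$, every assignment accepted on $\omega$ has its label in $L_i(Q_i(\omega))$ for at most $\eps M$ stages $i$.

\begin{theorem}\label{thm:test}
For every constant $\eps\in(0,1)$, a deterministic polynomial-time algorithm turns every sufficiently large 3-CNF formula $\varphi$ into an explicitly listed path test with
\[
|\Omega|\ \ge\ \Lambda:=\big\lfloor n^{\tau/(10(\log\log n)^6)}\big\rfloor .
\]
If $\varphi$ is satisfiable, so is the test. Otherwise, the test is $(\Lambda,\eps)$-sound.
\end{theorem}

\section{Overview of the Reductions}\label{sec:overview}

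\paragraph*{Why a Path?}
Padding lets us give each terminal a private network, with all networks sharing the same priced arcs. We want one set of arcs to serve all terminals when $\varphi$ is satisfiable. Otherwise, we want the terminals to need almost disjoint sets.

Two constraints arise. First, a path that crosses a shared arc remembers nothing except which arc it crossed. So it cannot read several answers of a PCP and compare them afterwards, unless the arcs in between carry those answers. This is why registers live on intervals. Second, a terminal can cheat by buying private arcs for a part of its path. For a gap of $(1-\eps)|T|$, cheating must fail even if that part is almost the whole path. This is what $(\Lambda,\eps)$-soundness expresses.

\paragraph*{Nested Links.}
To verify claims about a low-degree polynomial $f$, one passes a random surface through the claimed points. One prover reports $f$ at a random point of the surface, without seeing the surface. Another holds the restriction of $f$ to the surface, without seeing the point. The restriction is too long to write down, so it is encoded as a polynomial of much smaller degree, and the process repeats.

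We place the two provers at the two ends of an interval of stages, which we call a \emph{link}. The next link starts at the second prover and points back into the interval. The links thus shrink from alternate sides. A reported value can be carried along the inside of its link, and it never has to cross the stage from which its point must be hidden.

\paragraph*{Redundancy.}
One chain of $D\approx\log\log n$ links fails if the prover controls a single endpoint. Running all possible chains separately would be too expensive, as there are exponentially many in $D$. Instead, we create one link for each level and each ordered pair of stages. Its polynomial encodes the surfaces of all links that could precede it. There are only $O(D^3)$ links, and yet any $D+1$ interior stages support a complete chain.

The top link needs $\Theta(\log n)$ random bits, so we can afford only a constant number of copies of it. A constant number turns out to be enough.

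\section{Construction of the Path Test}\label{sec:pcp}

In this section we prove Theorem~\ref{thm:test}. Hidden constants may depend on $\eps$, and $n$ is large in terms of $\eps$.

\paragraph*{Parameters.}
Let $\F$ be the field with $2^b$ elements, where
\[
b=\Big\lceil\frac{\log n}{(\log\log n)^5}\Big\rceil,\qquad D=\lfloor\log(b/16)\rfloor,\qquad W=\lceil 2D/\eps\rceil,\qquad K=W+1 .
\]
Put $\eta=|\F|^{-\tau/4}$. For $0\le d\le D$, define $h_d$ and $s_d$ by
\[
h_d=5K\cdot2^{2^{D-d}},\qquad s_D=2h_D^2,\qquad s_d=h_ds_{d+1}\quad(d<D).
\]
Then $D+2\le\log\log n$, and
\begin{equation}\label{eq:par}
h_d^2=5Kh_{d-1},\qquad h_D=10K,\qquad s_0=2(5K)^{D+2}\,2^{2^{D+1}}\le|\F|^{1/8+o(1)} .
\end{equation}
Fix $U\subset\F$ of size $|\F|/2$, and let $\xi_1,\xi_2,\dots$ enumerate $\F\setminus U$. Fix $H\subset\F$ of size $2^{2^D}>|\F|^{1/32}$. Identify the positions of the proof in Theorem~\ref{thm:pcp} with points of $H^{m_0}$, where $2\le m_0=O((\log n)/b)$.

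\paragraph*{Base Construction.}
The base test has stages $0,1,\dots,W+1$.

\emph{Links.} A link is a triple $e=(d,i,j)$ with $|i-j|\ge2$. It has \emph{level} $d$, \emph{tail} $i$ and \emph{head} $j$. Its \emph{inner} stages are those strictly between $i$ and $j$. The stages of $e$ are its tail, its head and its inner stages.

The only link of level $0$ is the \emph{top link} $(0,0,W+1)$. For $1\le d\le D$, a \emph{parent} of the triple $(d,i,j)$ is a link of level $d-1$ that has head $i$ and has $j$ as an inner stage. The triple is a link if $|i-j|\ge2$ and it has a parent. Children and proper ancestors are defined accordingly. A link has at most $K$ parents, and there are $O(D^3)$ links. Let $m_e=m_0$ for the top link and $m_e=5$ for all others.

\emph{Randomness.} A string $\omega$ consists of the coins $\rho$ of the PCP verifier and, for each link $e$, elements
\[
x_e,x'_e\in\F^{m_e},\qquad\theta_e=(u_e,v_e)\in U\times\F .
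\]
Each link $e$ has \emph{claim points} $z_{e,1},\dots,z_{e,\ell_e}\in\F^{m_e}$. For the top link, they are the $\ell_e=O(\log n)$ positions that the verifier reads on $\rho$. If $e$ has level $d\ge1$ and parents $e^1,\dots,e^{\ell_e}$, listed in a fixed order, then
\begin{equation}\label{eq:claim}
z_{e,l}=\big(\xi_l,\ u_{e^l},\ u_{e^l}^{\,h_{d-1}},\ v_{e^l},\ v_{e^l}^{\,h_{d-1}}\big).
\end{equation}
Let $\gamma_e$ be the curve of degree less than $\ell_e$ with $\gamma_e(\xi_l)=z_{e,l}$ for all $l\le\ell_e$. Define
\[
Z_e(u)=\prod_{l\le\ell_e}(u-\xi_l),\qquad\Gamma_e(u,v)=\gamma_e(u)+Z_e(u)(x_e+vx'_e),\qquad y_e=\Gamma_e(\theta_e).
\]
Note that $\Gamma_e(\xi_l,v)=z_{e,l}$ for every $v$, and that $Z_e(u_e)\ne0$.

\emph{Questions.} The question at stage $i$ consists of
\begin{itemize}
\item $\rho$, if $i\ge1$;
\item $y_e$, for each link $e$ with tail $i$;
\item $(x_e,x'_e)$, for each link $e$ with head $i$;
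\item $(x_e,x'_e,\theta_e)$, for each link $e$ that has $i$ as an inner stage.
\end{itemize}
A stage \emph{knows} a quantity if the quantity is a function of its question.

\emph{Registers.} There are three kinds.
\begin{itemize}
\item The register $\beta$ holds one bit $\beta_l$ for each query of the verifier. It is alive at stages $1,\dots,W+1$.
\item For each link $e$, the register $a_e\in\F$ is alive at the tail and the inner stages of $e$.
\item For each link $e$ of level $D$, the register $P_e$ holds a bivariate polynomial with individual degrees less than $h_D^2$. It is alive at the head of $e$ and at the inner stage next to the head.
\end{itemize}

\emph{Checks.} Given $\omega$ and an assignment, we define \emph{claimed values} $\alpha_{e,l}$ and a value $w_e$ by induction on the level. For the top link, $\alpha_{e,l}=\beta_l$. For any other link, $\alpha_{e,l}=w_{e^l}$. Let $I_e$ be the polynomial of degree less than $\ell_e$ with $I_e(\xi_l)=\alpha_{e,l}$ for all $l$. Define $w_e$ by
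\begin{equation}\label{eq:w}
a_e=I_e(u_e)+Z_e(u_e)\,w_e .
\end{equation}
Stage $1$ checks that the PCP verifier accepts the answers $\beta$ on $\rho$. For each link $e$ of level $D$, the inner stage next to the head checks that $P_e(\theta_e)=w_e$. A label is legal if it passes all checks of its stage. Part (b) below shows that each check involves only registers alive at its stage.

\begin{lemma}\label{lem:facts}
Let $e$ be a link.
\begin{enumerate}
\item[(a)] Every non-tail stage of $e$ is an inner stage of every proper ancestor of $e$. The tail of $e$ is a non-tail stage of every proper ancestor.
\item[(b)] Every non-tail stage of $e$ knows the claim points of $e$ and $\Gamma_e$. Its question and label together determine $I_e$.
\item[(c)] For any set of links, replacing the coordinate $x_e$ of $\omega$ by $y_e$ for each link $e$ in the set is a bijection of $\Omega$.
\end{enumerate}
\end{lemma}

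\begin{proof}
The tail of $e$ is the head of each parent, and the other stages of $e$ are inner stages of each parent. Induction gives (a).

A non-tail stage of $e$ is at least $1$. So it knows $\rho$, and $\beta$ is alive there. By (a), it knows $\theta_{e'}$ and has $a_{e'}$ alive for every proper ancestor $e'$. It also knows $x_e$ and $x'_e$. This gives (b).

For (c), fix $\rho$ and all $x'_e$ and $\theta_e$. This fixes all claim points. Each map $x_e\mapsto y_e$ is then an invertible affine map.
\end{proof}

Apply (c) to the links with tail $i$. The question at stage $i$ becomes a projection onto some of the coordinates. Hence its fibers have size a power of two, as required.

\paragraph*{Completeness.}
Let $\pi$ be a proof that the verifier always accepts. For each link $e$ we define a polynomial $f_e$ on $\F^{m_e}$ and a bivariate polynomial $p_e$. We maintain that $p_e$ has individual degrees less than $h_d^2$ when $e$ has level $d$.

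For the top link, $f_e$ is an extension of $\pi$ with individual degrees less than $|H|$. Given $f_e$, let $J_e$ be the polynomial of degree less than $\ell_e$ with $J_e(\xi_l)=f_e(z_{e,l})$ for all $l$. Then $f_e\circ\Gamma_e-J_e(u)$ vanishes identically at $u=\xi_l$ for each $l$. So we can define $p_e$ by
\begin{equation}\label{eq:p}
f_e\circ\Gamma_e=J_e(u)+Z_e(u)\,p_e(u,v).
\end{equation}
The individual degrees of $p_e$ are at most $\ell_e\deg f_e$. For the top link, this is $O(\log^2n)\,|H|<h_0^2$.

Now let $e$ have level $d\ge1$, and put $h=h_{d-1}$. For each parent $e^l$, write the exponents of $p_{e^l}$ in base $h$. This gives a polynomial $\tilde p_l$ with individual degrees less than $h$ such that $\tilde p_l(u,u^h,v,v^h)=p_{e^l}(u,v)$. Let $f_e(X_0,\dots,X_4)$ be the polynomial of degree less than $\ell_e$ in $X_0$ that equals $\tilde p_l(X_1,\dots,X_4)$ at $X_0=\xi_l$. Then $\deg f_e<K+4h\le5h$, so $\ell_e\deg f_e<5Kh=h_d^2$. By~\eqref{eq:claim},
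\begin{equation}\label{eq:pass}
f_e(z_{e,l})=p_{e^l}(\theta_{e^l}).
\end{equation}

Let $\beta$ be the answers given by $\pi$, and set $a_e=f_e(y_e)$ and $P_e=p_e$. For the top link, $I_e=J_e$. Whenever $I_e=J_e$, equations~\eqref{eq:w} and~\eqref{eq:p} give $w_e=p_e(\theta_e)$. By~\eqref{eq:pass} and induction, both identities hold for all links. Hence the assignment is accepted.

It remains to see that each label depends only on the question of its stage. For fixed $\pi$, the polynomial $f_e$ is determined by the surfaces and claim points of the proper ancestors of $e$. By Lemma~\ref{lem:facts}(a,b), every stage of $e$ therefore knows $f_e$. The tail and the inner stages know $y_e$, so they know $a_e$. The non-tail stages know $p_e$. All stages other than $0$ know $\beta$. Thus the base test is satisfiable.

\paragraph*{Soundness.}
A \emph{chain} is a sequence of stages $i_0=0,\ i_1=W+1,\ i_2,\dots,i_{D+1}$ such that each $e_d=(d,i_d,i_{d+1})$ is a link and $e_{d-1}$ is a parent of $e_d$ for $1\le d\le D$.

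Any $D+1$ stages from $\{1,\dots,W\}$ contain the stages $i_2,\dots,i_{D+1}$ of a chain. Indeed, pick alternately the smallest and the largest unused stage, starting with the smallest, until $D$ stages are picked. The remaining stage is an inner stage of every $e_d$.

\begin{lemma}\label{lem:chain}
Let $\varphi$ be unsatisfiable. Fix a chain and a table $\Pi_d$ for each of its stages $i_d$. With probability at least $1-|\F|^{-\tau/5}$ over $\omega$, no assignment accepted on $\omega$ has label $\Pi_d(Q_{i_d}(\omega))$ at stage $i_d$ for all $0\le d\le D+1$.
\end{lemma}

\begin{proof}
We first decode some polynomials from the tables. Let $0\le d\le D$. In the question at stage $i_d$, let the entry $y_{e_d}$ vary and keep the other entries fixed. The register $a_{e_d}$ in the answer of $\Pi_d$ then defines a function $A_d:\F^{m_{e_d}}\to\F$. Let $\hat f_d$ be the first member of $S_{s_d}(A_d)$, in a fixed order, that agrees with $A_d$ at $y_{e_d}$. If there is none, let $\hat f_d=0$. Thus stage $i_d$ knows $\hat f_d$.

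Let $\hat p_D$ be the register $P_{e_D}$ in the answer of $\Pi_{D+1}$. For $d<D$, let $e_d$ be the $l$-th parent of $e_{d+1}$, and put
\[
\hat p_d(u,v)=\hat f_{d+1}(\xi_l,u,u^{h_d},v,v^{h_d}).
\]
In both cases $\deg\hat p_d\le s_d$. Let $\hat I_d$ be the polynomial $I_{e_d}$ computed from the question at stage $i_{d+1}$ and the answer of $\Pi_{d+1}$, as in Lemma~\ref{lem:facts}(b). Put
\[
\hat g_d(u,v)=\hat I_d(u)+Z_{e_d}(u)\,\hat p_d(u,v).
\]
Stage $i_{d+1}$ knows $\hat g_d$. Let $\mathcal B_d$ be the event that $\hat g_d(\theta_{e_d})=A_d(y_{e_d})$, although $\hat g_d$ and $\hat f_d\circ\Gamma_{e_d}$ are different polynomials.

\begin{claim}\label{cl:bad}
$\Pr[\mathcal B_d]\le4\eta$.
\end{claim}

\begin{proof}
Write $e=e_d$. By Lemma~\ref{lem:facts}(c), we may use $y_{e'}$ as a coordinate of $\omega$ in place of $x_{e'}$ for every child $e'$ of $e$. Fix all of the resulting coordinates except $x_e$, $x'_e$ and $\theta_e$. These three remain independent and uniform, and the claim points of $e$ are fixed.

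We examine the questions at the two ends of $e$. For a child $e'$, the old coordinate $x_{e'}$ occurs only in questions at non-tail stages of $e'$. These are inner stages of $e$, so it occurs at neither end of $e$. The point $y_{e'}$ of a child is fixed. For any other link $e''\ne e$, the point $y_{e''}$ depends only on $x_{e''},x'_{e''},\theta_{e''}$, on $\rho$, and on the $\theta$'s of the parents of $e''$. So it is fixed too.

It follows that the question at the tail of $e$ varies only in $y_e$. The question at the head varies only in $(x_e,x'_e)$. Hence $A_d$ is a fixed function, and $\hat g_d$ depends only on $(x_e,x'_e)$.

For each value of $u_e$, the pair $(x_e,x_e')$ corresponds bijectively to the base point and direction of the line $v\mapsto\Gamma_e(u_e,v)$. The polynomial $\hat g_d(u_e,\cdot)$ has degree at most $s_d$. By Lemma~\ref{lem:list}, the probability that $\hat g_d(\theta_e)=A_d(y_e)$ and $y_e$ is not explained is at most $3\eta$.

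If $\mathcal B_d$ occurs and $y_e$ is explained, then some $f\in S_{s_d}(A_d)$ satisfies $f\circ\Gamma_e\ne\hat g_d$ and $(f\circ\Gamma_e)(\theta_e)=\hat g_d(\theta_e)$. Both polynomials are independent of $\theta_e$. By~\eqref{eq:par}, their degrees are at most $(\ell_e+1)s_d\le|\F|^{1/4}$. The Schwartz--Zippel lemma and a union bound over $f$ bound the probability by
\[
\frac4\eta\cdot\frac{|\F|^{1/4}}{|U|}\le8|\F|^{-1/2}\le\eta. \qedhere
\]
\end{proof}

Suppose that no $\mathcal B_d$ occurs and that an accepted assignment agrees with all the tables. Then $\hat I_d=I_{e_d}$ and $A_d(y_{e_d})=a_{e_d}$ for all $d$. We show by downward induction that $\hat p_d(\theta_{e_d})=w_{e_d}$.

For $d=D$, this is one of the checks. If it holds for $d$, then~\eqref{eq:w} gives $\hat g_d(\theta_{e_d})=a_{e_d}$. Since $\mathcal B_d$ does not occur, $\hat g_d=\hat f_d\circ\Gamma_{e_d}$. Substituting $u=\xi_l$ yields
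\begin{equation}\label{eq:true}
\alpha_{e_d,l}=\hat f_d(z_{e_d,l})\qquad\text{for all }l .
\end{equation}
If $d\ge1$, choose $l$ to be the index of the parent $e_{d-1}$. Then~\eqref{eq:true} says that $w_{e_{d-1}}=\hat p_{d-1}(\theta_{e_{d-1}})$, which completes the induction.

For $d=0$, equation~\eqref{eq:true} says that $\beta$ consists of the values of $\hat f_0$ at the queried positions. So on $\rho$ the verifier accepts the Boolean proof that has a $1$ exactly where $\hat f_0$ equals $1$. The question at stage $0$ is just $y_{e_0}$, which is independent of $\rho$ by Lemma~\ref{lem:facts}(c). Hence this proof is independent of $\rho$, and it is accepted with probability at most $1/n$. The total error is at most $4(D+1)\eta+1/n\le|\F|^{-\tau/5}$.
\end{proof}

\paragraph*{Final Construction.}
Take $B=\lceil4/\eps\rceil$ copies of the base test, with independent random strings and separate registers. The final test has $M=BW$ stages, divided into $B$ consecutive \emph{blocks} of length $W$. Copy $c$ runs its stages $1,\dots,W$ in block $c$. It stays at its stage $0$ during all earlier blocks, and at its stage $W+1$ during all later blocks.

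The question and the label at a final stage are the tuples of the current questions and labels of the copies. A label is legal if all its components are legal. Every register is still alive on an interval, and the fibers are products of fibers. If $\varphi$ is satisfiable, the tables of the copies show that the final test is satisfiable.

Let $\varphi$ be unsatisfiable, and fix lists of size at most $\Lambda$. Enlarge them so that, at each stage, they are the answers of $\Lambda$ tables. Suppose an assignment accepted on $\omega$ has a listed label at more than $\eps M\ge2W+BD$ stages. Then at least three blocks contain $D+1$ or more such stages. Let $c$ be the middle one of three such blocks. There is a listed label before block $c$, where copy $c$ is at stage $0$. There is another after block $c$, where copy $c$ is at stage $W+1$. Together with $D$ suitable stages of block $c$, these form a chain of copy $c$ on which all labels are listed.

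There are at most $(M\Lambda)^{D+2}$ ways to choose these final stages and one table at each. Fix such a choice, and fix the random strings of all copies other than $c$. The chosen tables then restrict to tables of copy $c$, so Lemma~\ref{lem:chain} applies. Since $\Lambda^{D+2}\le|\F|^{\tau/10}$ and $M^{D+2}=|\F|^{o(1)}$, the fraction of such strings $\omega$ is at most
\[
(M\Lambda)^{D+2}\,|\F|^{-\tau/5}\le|\F|^{-\tau/10+o(1)}\le\eps .
\]
Thus the test is $(\Lambda,\eps)$-sound.

\paragraph*{Size.}
One copy uses $O(\log n)+O(m_0b)+O(D^3b)=O(\log n)$ random bits. In one of its labels, $\beta$ takes $O(\log n)$ bits, and the registers $a_e$ take $O(D^3b)$ bits. At most $3K$ registers $P_e$ are alive at a stage, and each has $(10K)^4$ coefficients. They take $O(K^5b)=O(\log n)$ bits.

There are constantly many copies. So $\Omega$ and all $\Sigma_i$ have polynomial size, and the test can be listed in polynomial time. Also $|\Omega|\ge|\F|\ge\Lambda$. This proves Theorem~\ref{thm:test}.

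\section{Inapproximability in Terms of the Number of Terminals}\label{sec:dst}

Take the path test of Theorem~\ref{thm:test} and an integer $q\ge2$ with $q^2/\eps\le\Lambda$. We first build networks that share their priced arcs. We then join them into a $k$-DST instance with $q$ terminals.

\paragraph*{Base Construction.}
Let $\mathbb K$ be the field with $|\Omega|$ elements, and choose distinct $\zeta_1,\dots,\zeta_q\in\mathbb K$. For each stage $i$ and question $Q$, fix a map $\phi_{i,Q}$ from $\mathbb K$ onto $Q_i^{-1}(Q)$ with all preimages of equal size. Such a map exists because the sizes are powers of two.

A \emph{slot} is a tuple $s=(i,\omega_0,\mu,\mu')\in[M]\times\Omega\times\mathbb K\times\mathbb K$. It has stage $i$ and question $Q=Q_i(\omega_0)$. To each $j\in[q]$ it assigns the string
\[
\omega_j(s)=\phi_{i,Q}(\mu+\zeta_j\mu').
\]
Let $\mathcal S$ be the set of slots. For a uniformly random slot:
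\begin{itemize}
\item given $(i,Q)$, the strings $\omega_1(s),\dots,\omega_q(s)$ are pairwise independent and uniform in $Q_i^{-1}(Q)$;
\item consequently, $(i,\omega_j(s))$ is uniform in $[M]\times\Omega$ for every $j$.
\end{itemize}
Order the slots by stage, breaking ties arbitrarily. For each slot $s$ of stage $i$ and each $\lambda\in\Sigma_i$, create a \emph{priced arc} $[s,\lambda]$ of cost one, with two new endpoints.

For each $j\in[q]$ and $\omega\in\Omega$ we define a network $\mathcal N_{j,\omega}$. Let $s^1<\dots<s^t$ be the slots with $\omega_j(s)=\omega$. Every stage occurs among them. The network contains the priced arcs of these slots, a new source, a new sink, and the following arcs, called \emph{connectors}. Here $\lambda$ and $\lambda'$ range over labels that are legal for $\omega$.
\begin{enumerate}
\item A connector goes from the source to the start of each $[s^1,\lambda]$.
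\item A connector goes from the end of $[s^l,\lambda]$ to the start of $[s^{l+1},\lambda']$ whenever $\lambda$ and $\lambda'$ agree on their common registers. If the two slots have the same stage, this means $\lambda=\lambda'$.
\item A connector goes from the end of each $[s^t,\lambda]$ to the sink.
\end{enumerate}
We say that $j$ \emph{owns} these connectors. Different networks have different connectors, even if their endpoints coincide. Networks with the same $j$ are vertex-disjoint.

Since registers live on intervals, the source-sink paths of $\mathcal N_{j,\omega}$ correspond exactly to the assignments accepted on $\omega$. Call a set $F$ of priced arcs \emph{sufficient} if every network has a source-sink path whose priced arcs all lie in $F$.

\begin{lemma}\label{lem:gap}
If $\varphi$ is satisfiable, some sufficient set has size $|\mathcal S|$. Otherwise, every sufficient set has size at least $(1-3\eps)q|\mathcal S|$.
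\end{lemma}

\begin{proof}
If the tables $\Pi_i$ satisfy the test, take the arc $[s,\Pi_i(Q)]$ for each slot $s$ with stage $i$ and question $Q$.

Now let $\varphi$ be unsatisfiable and let $F$ be sufficient. In each network $\mathcal N_{j,\omega}$ choose a path whose priced arcs lie in $F$. Let $\lambda_j(i,\omega)$ be its label at stage $i$. Define
\[
L_i(Q)=\Big\{\lambda:\ \Pr_{\omega\in Q_i^{-1}(Q)}[\lambda_j(i,\omega)=\lambda]\ge\eps/q\text{ for some }j\Big\}.
\]
These lists have size at most $q^2/\eps\le\Lambda$.

Pick a random slot $s$, with stage $i$ and question $Q$, and put $\lambda_j=\lambda_j(i,\omega_j(s))$. All the arcs $[s,\lambda_j]$ lie in $F$. Fix $j$. By soundness, $\lambda_j\in L_i(Q)$ with probability at most $2\eps$. Condition on values of $i$, $Q$ and $\omega_j(s)$ for which $\lambda_j\notin L_i(Q)$. By pairwise independence, each $j'\ne j$ has $\lambda_{j'}=\lambda_j$ with probability less than $\eps/q$.

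So with probability at least $1-3\eps$, the label $\lambda_j$ differs from all the other $\lambda_{j'}$. Summing over $j$, the set $F$ contains at least $(1-3\eps)q$ arcs per slot on average.
\end{proof}

\paragraph*{Final Construction.}
Keep the priced arcs, the sources and the sinks. All arcs added below have cost zero. Let $C$ be the total number of connectors.
\begin{enumerate}
\item Add a root $r$, with an arc to every source.
\item Replace each connector $c$, going from $x$ to $y$, by new vertices $c^0,c^1,c^2$ and the arcs
\[
x\to c^1\to c^2\to y,\qquad r\to c^0\to c^1 .
\]
\item For each $j\in[q]$, add a terminal $t_j$. It receives an arc from the sink of each $\mathcal N_{j,\omega}$, from $c^0$ for each connector $c$ that $j$ owns, and from $c^2$ for every other connector $c$.
\end{enumerate}
Set $k=|\Omega|+C$, which is the indegree of every terminal. The digraph is simple. It is acyclic because all connectors respect the order of the slots. We may assume that solutions contain all arcs of cost zero.

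\paragraph*{Completeness.}
Let $F$ be sufficient, and fix $j$. For each connector that $j$ owns, use the path $r\to c^0\to t_j$. For every other connector, use $r\to c^0\to c^1\to c^2\to t_j$. For each $\omega$, go from $r$ to the source of $\mathcal N_{j,\omega}$, follow a path whose priced arcs lie in $F$, and continue to $t_j$. These $k$ paths are internally vertex-disjoint.

\paragraph*{Soundness.}
Suppose a solution with priced arcs $F$ contains $k$ arc-disjoint paths from $r$ to $t_j$. They use every arc entering $t_j$.

If $j$ does not own the connector $c$, then the only arc entering $c^2$ lies on the path that ends with $c^2\to t_j$. So no path uses $c^2\to y$. If $j$ owns $c$, then the only arc entering $c^0$ lies on the path that ends with $c^0\to t_j$. So no path uses $c^0\to c^1$.

Trace backwards the path that reaches $t_j$ from the sink of $\mathcal N_{j,\omega}$. It uses only connectors owned by $j$, and it traverses each of them all the way from $x$ to $y$. It therefore contains a source-sink path of $\mathcal N_{j,\omega}$. Hence $F$ is sufficient.

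\paragraph*{Hardness Gap.}
For both notions of disjointness, the optimum equals the minimum size of a sufficient set. Run the construction with $\eps/4$ in place of $\eps$. By Lemma~\ref{lem:gap}, the optimum is at most $|\mathcal S|$ if $\varphi$ is satisfiable, and more than $(1-\eps)q|\mathcal S|$ otherwise. An infeasible output can be recognized in polynomial time, and it certifies that $\varphi$ is unsatisfiable.

There is an integer $a$, depending only on $\eps$, such that the graph has at most $N=n^a$ vertices for every allowed value of $q$. Choose $q=q(N)$. This value is allowed for large $n$, because
\[
\log q(N)\le\frac{a\log n}{(\log\log n)^7}=o(\log\Lambda).
\]
Finally, add isolated vertices until there are exactly $N$ vertices. This proves Theorem~\ref{thm:dst}.

\section{Inapproximability for $k$-GST}\label{sec:gst}

\paragraph*{Reduction.}
Start from the networks of Section~\ref{sec:dst}, and regard the priced arcs as undirected edges. Add a root $r$ joined to every source. Replace each connector $c$ from $x$ to $y$ by a vertex $c$ and four edges $xc$, $cy$, $rx$, $ry$. Parallel edges may be subdivided. All new edges have cost zero.

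The group $T_j$ consists of new vertices of degree one, which we call leaves:
\begin{itemize}
\item two leaves at $x$, for each connector from $x$ to $y$ that $j$ owns;
\item two leaves at $c$, for every other connector $c$;
\item one leaf at the sink of each $\mathcal N_{j,\omega}$.
\end{itemize}
Set $k=|T_j|=2C+|\Omega|$.

\paragraph*{Completeness.}
Let $F$ be sufficient, and fix $j$. For each connector, send one unit of flow along each of its edges $rx$ and $ry$. If $j$ does not own it, continue both units to $c$ and into the two leaves there. If $j$ owns it, move the unit at $y$ through $c$ to $x$, and send both units into the two leaves at $x$.

For each $\omega$, add one more unit from $r$ through $\mathcal N_{j,\omega}$ to the leaf at its sink, using only priced edges in $F$. This unit crosses connectors from $x$ to $y$, so it cancels the earlier flow on them. The result is an integral flow of value $k$ with at most one unit on each edge. It contains the required paths.

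\paragraph*{Soundness.}
Let $F$ be the priced edges of a solution, and suppose that $\mathcal N_{j,\omega}$ has no source-sink path with priced arcs in $F$. Let $X_0$ be the set of vertices that can reach the sink in this directed network, using only priced arcs in $F$. The source is not in $X_0$, and no edge of $F$ has exactly one end in $X_0$.

Form $X$ by adding to $X_0$ the vertex $c$ of each connector from $x$ to $y$ in two cases: when $j$ owns it and $y\in X_0$, and when $j$ does not own it and $x$ or $y$ lies in $X_0$. Note that if $j$ owns it and $y\in X_0$, then $x\in X_0$.

A connector with no endpoint in $X_0$ has no edge entering $X$ and no leaf attached to $X$. A connector with both endpoints in $X_0$ has exactly two edges entering $X$, namely $rx$ and $ry$. A connector with one endpoint in $X_0$ also has exactly two: one edge at $r$, and one of $xc$ and $cy$. In the last two cases, its two leaves in $T_j$ are attached to $X$.

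The leaf at the sink is attached to $X$ as well. So, ignoring edges to leaves, fewer edges of the solution enter $X$ than there are leaves of $T_j$ attached to $X$. But $k$ edge-disjoint paths to $T_j$ must reach every one of its leaves. This contradiction shows that $F$ is sufficient.

\paragraph*{Hardness Gap.}
The optimum is again the minimum size of a sufficient set, and there are $q$ groups. The last paragraph of Section~\ref{sec:dst} applies unchanged. This proves Theorem~\ref{thm:undirected} for $k$-GST.

\section{Inapproximability for $k$-ST}\label{sec:st}

We apply the vertex-doubling reduction of Lando and Nutov~\cite{LN09} to the digraph $(V,E)$ of Section~\ref{sec:dst}. We include the argument to show that it preserves the number of terminals.

\paragraph*{Reduction.}
Replace each vertex $v\ne r$ by two vertices $v^+$ and $v^-$, and write $r^+=r$. Each arc $u\to v$ becomes an edge $u^+v^-$ of the same cost. For all $v\neq r$, add the edges $rv^+$ and $v^+v^-$, and the edges $v^-t^-$ for all $t\in T\setminus\{v\}$. These edges have cost zero. The new terminals are the vertices $t^-$ with $t\in T$, and the requirement is $k'=k+|V|-1$.

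\paragraph*{Completeness.}
Take $k$ internally disjoint directed paths from $r$ to $t$. Replace each path $r,v_1,\dots,v_p,t$ by the $p+1$ paths
\[
(r,v_1^-,t^-),\qquad(r,v_l^+,v_{l+1}^-,t^-)\ \ (1\le l<p),\qquad(r,v_p^+,t^-).
\]
Add $(r,t^+,t^-)$, and add $(r,v^+,v^-,t^-)$ for every vertex $v$ on none of the paths. This gives $k'$ internally disjoint paths.

\paragraph*{Soundness.}
Suppose a set of arcs lacks $k$ internally disjoint paths from $r$ to $t$. There is no arc from $r$ to $t$. So, by Menger's theorem, some $X\subseteq V\setminus\{r,t\}$ with $|X|<k$ separates $t$ from $r$. Let $R$ be the set of vertices other than $r$ that remain reachable from $r$ after $X$ is deleted.

In the undirected graph, delete $v^-$ for $v\in R$, both copies of each $v\in X$, and $v^+$ for every other $v\ne r$. This deletes $|V|-1+|X|<k'$ vertices. No edge of the corresponding undirected solution joins $\{r\}\cup\{v^+:v\in R\}$ to the other remaining vertices, which include $t^-$. So that solution is infeasible.

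\paragraph*{Hardness Gap.}
The optimum and the number of terminals are unchanged, and the number of vertices at most doubles. Choosing $N$ and $q$ as in Section~\ref{sec:dst} completes the proof of Theorem~\ref{thm:undirected}.

\end{document}
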